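\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LL}{\mathcal L}
\newcommand{\AAA}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\SSS}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\stage}[1]{\par\smallskip\noindent\textit{#1}\ }

\title{Directed Disjoint Paths in Minor-Closed Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a fixed number $k$ of terminal pairs, the disjoint paths problem can be solved in polynomial time in undirected graphs. In digraphs it is NP-complete already for $k=2$. In 1994 Schrijver solved it for planar digraphs, by a method that covers every fixed surface but does not cover vortices.

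We prove that, for every graph $H$ and every $k$, the directed problem can be solved in time $n^{O(\log n)}$ when the underlying graph has no $H$-minor. Hence it is not NP-hard on any proper minor-closed class, unless all of NP can be solved in quasi-polynomial time. On these classes the same bound holds for testing a fixed topological or butterfly minor.

The proof rests on an irrelevant vertex theorem for digraphs drawn on a surface with vortices: a vertex enclosed by $C\log n$ concentric cycles of alternating orientation can be deleted. In contrast to the undirected and the planar case, the logarithm is necessary, even for two paths.
\end{abstract}

\maketitle

\section{Introduction}

Few algorithmic questions have shaped structural graph theory as much as the \emph{$k$-disjoint paths problem}. It asks, for a graph and $k$ pairs $(s_i,t_i)$ of terminals, for pairwise vertex-disjoint paths from $s_i$ to $t_i$. Robertson and Seymour \cite{GM13} solved it in polynomial time for every fixed $k$. Their algorithm removes \emph{irrelevant} vertices, whose deletion does not change the answer, until the tree-width is small. Such vertices exist because of the grid theorem \cite{GM5} and the linkage theorems of \cite{GM21,GM22}; see also \cite{KW}.

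In digraphs the problem is NP-complete for $k=2$, as shown by Fortune, Hopcroft and Wyllie \cite{FHW}. For fixed $k$ it is polynomial in acyclic digraphs \cite{FHW} and, more generally, in digraphs of bounded directed tree-width \cite{JRST}. Schrijver \cite{Sch} gave a polynomial algorithm for planar digraphs, and his method extends to any fixed surface. Cygan, Marx, Pilipczuk and Pilipczuk \cite{CMPP} proved that the planar case is fixed-parameter tractable.

Kawarabayashi and Kreutzer \cite{KK} proved the grid theorem for directed tree-width. Their bound has since been made elementary \cite{HKMM}, and a polynomial bound has been announced \cite{CILNS}. Among the main applications hoped for in \cite{KK} are a directed irrelevant vertex technique and a solution of the directed disjoint paths problem beyond planar graphs. Call a digraph \emph{$H$-minor-free} if its underlying undirected graph has no minor isomorphic to the graph $H$. A natural form of the second aim is the following.

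\begin{question}
Is the directed $k$-disjoint paths problem tractable on $H$-minor-free digraphs for all fixed $H$ and $k$, or is it NP-hard for some $H$ and $k$?
\end{question}

Of the ingredients of the graph minor structure theorem \cite{GM16}, clique-sums and apex vertices cause little trouble here. The obstacle is the vortices. A solution may have to enter a vortex an unbounded number of times, so its homology types cannot be enumerated as in \cite{Sch}. The undirected linkage theorems do not help, since they may reverse parts of a path. To our knowledge, the best bound so far for general $H$ was the running time $2^{O(\sqrt n\log n)}$ that follows from the separator theorem \cite{AST}. Our main result is the following.

\begin{theorem}\label{thm:main}
For every graph $H$ and every integer $k$ there is an algorithm that solves the directed $k$-disjoint paths problem on $H$-minor-free digraphs with $n$ vertices in time $n^{O(\log n)}$.
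\end{theorem}

So, unless every problem in NP has a quasi-polynomial algorithm, the class of all graphs is the only minor-closed class on which the problem is NP-hard for some fixed $k$. We do not obtain polynomial time, and our proof gives no explicit value for the constant in the exponent. The theorem extends to a class that also contains all acyclic digraphs, and it yields directed minor testing.

\begin{corollary}\label{cor:main}
Fix a graph $H$, an integer $k$ and a digraph $F$. For digraphs whose strong components are $H$-minor-free, one can solve the $k$-disjoint paths problem, and decide whether $F$ is a topological minor or a butterfly minor, in time $n^{O(\log n)}$.
\end{corollary}

The closest earlier work is \cite{CMPP}. There it is shown that, in a planar digraph, a vertex is irrelevant if it is enclosed by $2^{O(k^2)}$ concentric cycles of alternating orientation that enclose no terminal. We determine what becomes of this rule in the presence of vortices. Nearly embedded instances are defined in Definition~\ref{def:near}. A \emph{nest of order $r$} in such an instance is a sequence of $r$ disjoint directed cycles in the surface that bound nested discs and alternate in orientation.

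\begin{theorem}\label{thm:nest}
\begin{enumerate}
\item For all $h$ and $k$ there is a constant $C$ with the following property. If an $h$-nearly embedded instance with $k$ terminal pairs and $n$ vertices has a solution and a nest of order at least $C\log n$, then some solution avoids the closed disc bounded by the innermost cycle of the nest.
\item There is an $h$ such that for every $r$ there is a solvable $h$-nearly embedded instance with two terminal pairs, $2^{O(r)}$ vertices and a nest of order $r$, in which some vertex of the innermost cycle belongs to every solution.
\end{enumerate}
\end{theorem}

The digraphs in Part (2) exclude a fixed minor \cite{JW}. Hence, on minor-closed classes, no number of cycles that depends only on $H$ and $k$ makes a vertex irrelevant.

\medskip
\noindent\textbf{Organisation and outline of the proof.}
Section~\ref{sec:prelim} contains the definitions. Following \cite{CMPP}, we measure a curve in the surface by how often the edges crossing it change direction.

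The central step is in Section~\ref{sec:rewire}. If a solution crosses a disc in many parallel strands, then the strands can be reconnected, without crossings and without reversing any part of a path, so that a piece of the solution is no longer needed. For planar graphs such rerouting arguments appear in \cite{Adler,CMPP}. Along a vortex a new argument is required.

In Section~\ref{sec:irr} we combine this with a halving argument to prove Theorem~\ref{thm:nest}. Once all irrelevant vertices are deleted, a short curve leads from every point to a vortex or around a non-contractible loop. A solution that spirals may still cross these curves very often. Section~\ref{sec:spiral} finds a solution together with short curves that it crosses rarely.

These curves depend on the unknown solution. In Section~\ref{sec:alg} we replace their pieces by paths from a list of polynomial size. This gives a tree decomposition whose bags may be large, but can be enumerated and contain only $O(\log n)$ vertices of the solution. Section~\ref{sec:minor} deals with apex vertices and clique-sums.

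\section{Preliminaries}\label{sec:prelim}

\subsection{Linkages and near-embeddings}

Paths in digraphs are directed and may consist of one vertex. A \emph{linkage} is a set of pairwise vertex-disjoint paths, which we also treat as a subgraph. Its \emph{pattern} is the set of pairs formed by the first and last vertices of its paths. An \emph{instance} is a digraph $D$ on $n\ge2$ vertices with $k$ pairs of terminals. A \emph{solution} is a linkage whose pattern consists of these pairs.

A \emph{surface} is compact and connected and, until Section~\ref{sec:minor}, has non-empty boundary. It need not be orientable. Its boundary components are called \emph{cuffs}.

\begin{definition}[nearly embedded instance]\label{def:near}
An instance is \emph{$h$-nearly embedded} if $D$ is given as an edge-disjoint union $D_0\cup D_1\cup\dots\cup D_q$, where $1\le q\le h$, such that the following hold.
\begin{enumerate}
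\item $D_0$ is drawn in a surface $\Sigma$ of Euler genus at most $h$ with $q$ cuffs, and meets $\partial\Sigma$ only in vertices.
\item The \emph{vortices} $D_1,\dots,D_q$ are disjoint. The vertices that $D_i$ shares with $D_0$ are the vertices $u_1,\dots,u_m$ on the $i$-th cuff, in cyclic order. Moreover, $D_i$ has a path decomposition $X_1,\dots,X_m$ with $u_j\in X_j$ and $|X_j|\le h$. We call $X_j$ the \emph{bag of $u_j$}.
\item Every terminal lies in a vortex, and every vertex on a cuff has degree at most one in $D_0$.
\end{enumerate}
\end{definition}

In Sections~\ref{sec:prelim} to~\ref{sec:alg} we fix $h$ and $k$ and consider only such instances. The word \emph{bounded} and the $O$-notation refer to constants that depend only on $h$ and $k$.

A \emph{chord} of a solution $\LL$ is a component of $\LL\cap D_0$ that has an edge. By (3), both ends of a chord lie on $\partial\Sigma$, and each path of $\LL$ alternates between chords and paths in vortices. The bags met by a path in a vortex are consecutive. This gives the following fact.
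\begin{itemize}
\item[(V)] Let $I$ be a segment of a cuff with end vertices $u$ and $u'$. Every path in the vortex with one end on $I$ and the other end on the rest of the cuff meets the bag of $u$ or the bag of $u'$.
\end{itemize}

\subsection{Curves, steps and stacks}

All curves are in general position. In particular, they meet the drawing in finitely many points and cross edges transversally. They may pass through vertices.

\begin{definition}[step, length]
A \emph{step} is a curve that has no vertex in its interior and whose interior is crossed by edges from one side only. Here the two sides are followed continuously along the curve. The \emph{length} of a curve is the least number of steps into which it can be divided.
\end{definition}

An \emph{arc} is a simple curve with distinct ends that meets $\partial\Sigma$ exactly in its ends. Cutting $\Sigma$ along a finite non-empty set $\AAA$ of disjoint arcs gives a number of \emph{regions}. The \emph{degree} of a region is the number of sides of arcs on it. A region that is a disc is a \emph{leaf} if it has degree one, and a \emph{band} if it has degree two. The \emph{band graph} has vertex set $\AAA$ and one edge for each band, so its components are paths or cycles. A \emph{stack} is a path in the band graph.

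\begin{lemma}\label{lem:stacks}
If there are at most two leaves, then the band graph has at most $4-3\chi(\Sigma)$ components.
\end{lemma}

\begin{proof}
If a component is a cycle, then its bands cover $\Sigma$ and it is the only component. So assume that all components are paths. Each cut increases the Euler characteristic by one. Hence $\sum_F(\chi(F)-\deg(F)/2)=\chi(\Sigma)$, where $F$ ranges over the regions. A leaf contributes $1/2$, a band contributes $0$, and any other region contributes at most $-\deg(F)/6$. The regions other than bands therefore have total degree at most $2+6(1-\chi(\Sigma))$. Each component accounts for two units of this total.
\end{proof}

\subsection{Routing in a disc}

Let $G$ be a digraph drawn in a closed disc $R$ and meeting $\partial R$ only in vertices of degree at most one. Let $\mu$ be a set of disjoint ordered pairs of such vertices, no two of which cross on $\partial R$. We call $\mu$ \emph{realisable} in $G$ if it is the pattern of a linkage in $G$.

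Let $\gamma$ be a curve between two points of $\partial R\setminus G$. Its \emph{supply} is the word that lists its meetings with $G$ in order. We write $+$ for an edge that crosses from right to left, $-$ for any other edge, and a joker, which matches both signs, for a vertex. Its \emph{demand} lists the pairs of $\mu$ that separate the ends of $\gamma$, in order from the first end to the last. We write $+$ if the pair starts on the right of $\gamma$, and $-$ otherwise.

The next statement is a form of a theorem of Ding, Schrijver and Seymour \cite{DSS}. We include the short proof.

\begin{theorem}\label{thm:dss}
If $\mu$ is not realisable, then there is a curve whose demand is not a subsequence of its supply.
\end{theorem}

\begin{proof}
We use induction on $|\mu|$. Some pair $(s,t)\in\mu$ divides $\partial R$ into segments $\alpha$ and $\beta$ such that all other pairs lie on $\beta$. By symmetry, assume that the demand of a curve from $\alpha$ to $\beta$ begins with $+$. Let $F$ be the union of the faces that can be reached from $\alpha$ by a curve whose supply consists of minus signs. If such a curve reaches $\beta$, we are done. Otherwise a curve that leaves $F$ across an edge does so with sign $+$. The edges with $F$ on exactly one side thus form a flow from $s$ to $t$, and they contain an $s$--$t$ path $P$.

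Cut the disc along a curve close to $P$, on the side of $\beta$. The other pairs are not realisable in the part that contains them, so induction gives a curve $\gamma$ there. Its demand is not empty, so it has an end on $\beta$. If both ends are on $\beta$, we are done. Otherwise start on $\alpha$, go within $F$ to a vertex of $P$ next to the other end, and continue along $\gamma$. This puts $+$ in front of the demand, and some minus signs and one joker in front of the supply. The demand is still not a subsequence of the supply.
\end{proof}

\section{Taming Vortices}\label{sec:rewire}

The aim of this section is to show that many parallel pieces of a solution can always be reconnected more economically. At first we ignore whether the digraph contains the new connections.

\begin{definition}[rectangle, rewiring]
A \emph{rectangle} for a solution $\LL$ is a closed disc $R$ in the interior of $\Sigma$, with no vertex on its boundary, and with a left, top, right and bottom side. We require that $\LL\cap R$ consists of disjoint curves, the \emph{strands}, each of which joins the left and the right side, in either direction.

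The ends of the strands are the \emph{ports}. A port is an \emph{entry} if $\LL$ enters $R$ there, and an \emph{exit} otherwise. The components of $\LL\setminus\Int R$ that contain a port are the \emph{links}.

A \emph{rewiring} of $R$ is a set of disjoint pairs (entry, exit), no two of which cross on $\partial R$, such that
\begin{enumerate}
\item some port belongs to no pair, and
\item $\LL\setminus\Int R$, together with one new edge for each pair, contains a linkage with the pattern of $\LL$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:rewire}
There is a constant $M$ such that every rectangle with at least $M$ strands has a rewiring.
\end{theorem}

Any set of consecutive strands of $R$ forms a smaller rectangle. A rewiring of the smaller rectangle gives one of $R$, by keeping the other strands. In particular, the following holds.
\begin{itemize}
\item[(R)] If two consecutive strands lie on the same path of $\LL$, then $R$ has a rewiring.
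\end{itemize}
Indeed, we can pair the entry of the earlier strand with the exit of the later one.

\subsection{Rectangles that meet few chords}

\begin{lemma}\label{lem:few}
For every $q$ there is an $M_q$ such that a rectangle with at least $M_q$ strands, which lie on at most $q$ chords, has a rewiring.
\end{lemma}

\begin{proof}
Let $R$ be a rectangle without a rewiring whose strands lie on at most $q$ chords. The parts of these chords outside $\Int R$ are disjoint arcs of the surface $\Sigma\setminus\Int R$. An arc that bounds a leaf would join two ports that are consecutive on $\partial R$. These ports would lie on consecutive strands, contrary to (R), or on the same strand, which would give a cycle in $\LL$. So there is no leaf.

By Lemma~\ref{lem:stacks}, the arcs with both ends on $\partial R$ form a bounded number of stacks. The ends of the arcs of a stack form two intervals of ports. There are at most $2q$ other arcs, and we label each by the end of the chord that it contains. The \emph{shape} of $R$ records the cyclic order of the intervals and the labelled arcs on $\partial R$. It also records which intervals belong to the same stack, and whether that stack joins them in the same or in the reverse order. There are finitely many shapes.

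Given the shape, the way in which the arcs join the ports is determined by one word over $\{+,-\}$ for each stack, listing the directions of its arcs. Conversely, every tuple of words describes ports on a circle and directed arcs between them. Call a tuple \emph{solvable} if some non-crossing set of disjoint pairs (entry, exit) links the first vertex of each chord to its last vertex.

The tuple of $R$ is solvable, by its strands. Deleting a letter amounts to deleting an arc. As $R$ has no rewiring, its tuple is minimal among the solvable tuples in the componentwise subsequence order. By Higman's lemma \cite{Hig} this order has no infinite antichain. So each shape has finitely many minimal solvable tuples, and this bounds the number of strands.
\end{proof}

\subsection{Rectangles along a vortex}

Number the strands of a rectangle from bottom to top, and call the $i$-th strand with its two ports \emph{row $i$}. \emph{Gap $t$} lies between rows $t$ and $t+1$. A link \emph{spans} a gap if it has one port below it and one above it. The next lemma is the core of the paper.

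\begin{lemma}\label{lem:ladder}
For every $d$ there is an $N$ such that a rectangle with at least $N$ strands has a rewiring, provided that all but at most $d$ links join two ports on the same side and that every gap is spanned by at most $d$ links.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with arbitrarily many strands. We will remove an interval of rows from one of them. The difficulty is to carry the links across the removed interval without crossings.

\stage{Step 1. A recurrent word.}
Call a port \emph{exceptional} unless its link joins two ports on the same side. Give every link with two ports a \emph{track} in $\{1,\dots,d\}$, so that links spanning a common gap have different tracks. This is possible because interval graphs are perfect.

If we cut all links that span a gap, then the rows below the gap, with the links and half-links attached to them, form a linkage. Its ends are terminals or cut points. The \emph{summary} of the gap is the pattern of this linkage, where cut points are named by their tracks. Suppose that two gaps have the same summary. Then removing the rows between them, and gluing the half-links on equal tracks, does not change the pattern of $\LL$.

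The \emph{letter} of row $i$ records the direction of its strand and the summary of gap $i$. For each of its ports, it also records whether the port is exceptional and, if it is not, the track of its link and whether the other port of that link is higher or lower. There are finitely many letters.

The counterexamples contain arbitrarily long factors, that is, sequences of consecutive letters, without exceptional ports. By compactness there is a two-way infinite word $\omega$ all of whose finite factors are of this kind. By passing to a minimal subshift we may assume that $\omega$ is \emph{uniformly recurrent}: each of its factors occurs in every sufficiently long factor.

In $\omega$, every left port is matched with another left port, namely the nearest one with the same track in the recorded direction. As letters recur, there is a $\lambda$ such that matched ports are at most $\lambda$ rows apart. We call such a pair a \emph{left loop}. It \emph{opens} in its lower row and \emph{closes} in its upper row. It has \emph{type $A$} if it is directed upwards, and \emph{type $B$} otherwise. Right loops are defined in the same way. In Steps 2 and 3 all loops are left loops. Note that in each row exactly one of them opens or closes.

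\stage{Step 2. Resets.}
A \emph{state} $(t,S)$ consists of a gap $t$ and a set $S$ of loops that span it. It is \emph{full} if $S$ contains all loops that span $t$. Its \emph{profile} $(a,b)$ counts the loops of types $A$ and $B$ in $S$. It is an \emph{$XY$-state} if the loop of $S$ that opens last has type $X$ and the loop of $S$ that closes first has type $Y$.

A profile $(a,b)$ is \emph{good} if $ab=0$, or if there are both an $AB$-state and a $BA$-state with this profile. By discarding loops we see that every profile below a good profile is good.

For $t\le t'$, a \emph{run} from $(t,S)$ to $(t',S')$ is a set $U$ of loops, each spanning one of the gaps $t,\dots,t'$, such that those spanning $t$ form $S$ and those spanning $t'$ form $S'$. To obtain its \emph{word}, read the rows $t+1,\dots,t'$. Write $X$ when a loop of $U$ of type $X$ opens, and $X^{-1}$ when such a loop closes. Runs can be concatenated. A \emph{reset} is a run whose word is trivial in the free group on $A,B$ and that does not use all left ports of these rows.

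We claim that for every good profile there is a $T$ such that any two states $(t,S)$ and $(t',S')$ with this profile and with $t'\ge t+T$ are joined by a reset. We use induction on $a+b$. For the profile $(0,0)$ take $U=\emptyset$. Otherwise, let $X$ be the type of the loop of $S$ that closes first, and let $Y$ be the type of the loop of $S'$ that opens last.

Suppose that $X=Y$. Go on from $t$ until the first of these two loops has closed, and go back from $t'$ to just before the second one opens. We obtain two states with the same smaller profile, and by induction they are joined by a reset. The whole run has the word $X^{-1}\cdot1\cdot X=1$.

Suppose that $X\ne Y$. Then $ab>0$, so there is an $XY$-state with this profile. By uniform recurrence there is one between $t$ and $t'$ and far from both. By the first case, there is a reset from $(t,S)$ to this state and a reset from this state to $(t',S')$. This proves the claim.

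\stage{Step 3. Some full state has a good profile.}
Let $(a,b)$ be the lexicographically least profile of a full state. We may assume that $ab>0$. Put $p=a$ if every gap is spanned by at least $b$ loops of type $B$, and put $p=a+1$ otherwise. An \emph{$A$-interval} is an inclusion-maximal non-empty set of gaps that are all spanned by the same $p$ loops of type $A$. A \emph{$B$-interval} is defined likewise with $b$ loops of type $B$.

By the choice of $p$, the intervals cover all gaps, and the $A$-intervals alone do so if and only if the $B$-intervals do. Each row has only one left port. Therefore intervals of different types never begin at the same gap or end at the same gap, and one never begins immediately after the other ends.

Say that $J$ \emph{leads to} $I$ if they meet and $J$ both begins and ends before $I$ does. If a $B$-interval leads to an $A$-interval, then their $p+b$ loops form an $AB$-state at a common gap. In the opposite case they form a $BA$-state. If $p=a+1$, we can discard one loop of type $A$ and keep this property. So it suffices to show that both cases occur.

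Call an interval \emph{outer} if it is not contained in another one. The outer intervals cover all gaps and are linearly ordered. Suppose that both types occur among them. By recurrence, the type then changes in both ways along this order, and at each change one interval leads to the next.

Otherwise all outer intervals have the same type. The intervals of this type cover all gaps, and hence so do the intervals of the other type. Let $I$ be an outer interval, and let $J$ and $J'$ be intervals of the other type that contain its first and its last gap. Neither contains $I$, so $J$ leads to $I$ and $I$ leads to $J'$. Thus $(a,b)$ is good.

\stage{Step 4. The rewiring.}
Cancelling the word of a reset gives non-crossing pairs (entry, exit) of left ports. Each pair joins the upper port of a loop to the lower port of a loop of the same type. So the pairs and the loops form disjoint directed paths that join $S$ bijectively to $S'$, and possibly some cycles, which we ignore.

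Steps 2 and 3 apply to right loops as well. Choose a gap $s$ at which the full left state has a good profile, and a gap $s+u$, with $u\ge0$, at which the full right state has a good profile. The factor in rows $s-\lambda,\dots,s+u+\lambda$ recurs at positions $s_1<s_2<\cdots$, which we take far apart. For each $i$ there is a left reset between the full states at $s_i$ and $s_{i+1}$, and a right reset between the full states at $s_i+u$ and $s_{i+1}+u$.

These two resets induce a pair of permutations of tracks. Two partial products of these pairs are equal. By concatenation, we obtain positions $t<t'$ among the $s_i$, a left reset from $t$ to $t'$, and a right reset from $t+u$ to $t'+u$, both of which join every track to itself.

Take a counterexample that contains the rows $t-\lambda,\dots,t'+u+\lambda$ of $\omega$. Keep the strands in the rows up to $t$ and in the rows after $t'+u$. Add the pairs of the two resets. For $1\le i\le u$, pair the right port of row $t+i$ with the left port of row $t'+i$. These two rows have the same letter, so this pairs an entry with an exit. No two pairs cross, and some port is unused.

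On the left, the effect is to remove the rows $t+1,\dots,t'$ and to glue equal tracks. On the right, the rows $t+u+1,\dots,t'+u$ are removed, which leaves the same word. Links that span all these rows are unchanged. So the terminals are linked exactly as if the rows $t+1,\dots,t'$ had been removed on both sides. The gaps $t$ and $t'$ have the same summary. Hence we have found a rewiring, a contradiction.
\end{proof}

\subsection{Rewiring a general rectangle}

\begin{proof}[Proof of Theorem~\ref{thm:rewire}]
Let $N$ be given by Lemma~\ref{lem:ladder} for $d=4h+2k$. Let $q$ be a constant that is at least $2N(4-3\chi(\Sigma))$, and let $M\ge M_q$. Consider a rectangle $R$ with at least $M$ strands, and let $\AAA$ be the set of chords that meet it. By Lemma~\ref{lem:few} and (R), we may assume that $|\AAA|>q$ and that consecutive strands lie on different chords.

Walk through $R$ from bottom to top. The walk crosses every arc of $\AAA$, and it never crosses the same arc twice in a row. So only its first and its last region can be leaves. By Lemma~\ref{lem:stacks}, some component of the band graph has at least $2N$ arcs. The walk never turns back in a band. Each of its passages through this component is therefore complete, unless it contains the beginning or the end of the walk. As every arc is crossed, some $N$ consecutive strands lie, in order, on the chords $c_1,\dots,c_N$ of a stack. Let $R'$ be the rectangle formed by these strands.

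Let $u_i$ be the end of $c_i$ on the side of its left port. The part of $R'$ between two consecutive strands lies in a band and separates the two segments of $\partial\Sigma$ on that band. So $u_1,\dots,u_N$ lie in this order on a cuff. Moreover, if $I_t$ is the segment through $u_1,\dots,u_t$, then every chord other than $c_1,\dots,c_N$ that has an end on $I_t$ has both ends on $I_t$.

Consider a link of $R'$ with two ports, exactly one of which is among the first $t$ left ports. It contains a path in a vortex between $I_t$ and the rest of the cuff. By (V), there are at most $2h$ such links. The same holds on the right, so every gap is spanned by at most $4h$ links. Taking $t=N$ shows that at most $2h$ links join the two sides, and at most $2k$ links contain a terminal. By Lemma~\ref{lem:ladder}, $R'$ has a rewiring, and hence so does $R$.
\end{proof}

From now on $M$ denotes the constant of Theorem~\ref{thm:rewire}, chosen so that $M>2h+k$. It remains to see when the digraph can carry out a rewiring. Whenever we intersect $D$ with a disc, we subdivide the edges at the boundary of the disc.

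\begin{lemma}\label{lem:route}
Let $\mu$ be a rewiring of a rectangle $R$ with $m$ strands, and let $G$ be a subgraph of $D\cap R$ that contains the strands. If $\mu$ is not realisable in $G$, then some curve in $R$ joins the left side to the right side and has length at most $m$ with respect to $G$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the curve from Theorem~\ref{thm:dss}. Match its demand greedily in its supply, and divide $\gamma$ at the matched points. Every piece is a step, and there are at most $m$ pieces.

Suppose that neither end of $\gamma$ is on the right side. Let $I$ be the segment of $\partial R$ between these ends that avoids the right side. The strands with a port on $I$ separate the ends of $\gamma$. By considering the first meeting of $\gamma$ with each of them, we see that the signs of the ports on $I$ form a subsequence of the supply. But the demand is a subsequence of these signs, a contradiction. So one end is on the right side and, by symmetry, the other is on the left side.
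\end{proof}

\section{Getting an Irrelevant Vertex}\label{sec:irr}

In this section we prove Theorem~\ref{thm:nest}. The algorithm will use Part (1) in the following form. Put $\rho=(2M+1)(\log_2n+1)$.

\begin{theorem}\label{thm:shallow}
Let $\Delta$ be a closed disc in the interior of $\Sigma$ with no vertex on its boundary. If there is a solution, then there is one in which every vertex in $\Delta$ is joined to $\partial\Delta$ by a curve of length at most $\rho$.
\end{theorem}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:shallow}]
Call the components of $\LL\cap\Delta$ \emph{arches}. Fix a point of $\partial\Delta\setminus D$. The \emph{inside} of an arch is its closed side in $\Delta$ that avoids this point. The \emph{children} of an arch $K$ are the outermost other arches inside $K$. The \emph{weight} $w(K)$ is the number of vertices of $D$ in the inside of $K$. Choose a solution $\LL$ with the fewest arches. Subject to this, minimise the sum, over all arches, of the number of faces of $D\cap\Delta$ inside the arch.

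\stage{Claim 1. From every vertex $x$ of an arch $K$ there is a step, running between $K$ and its children, to $\partial\Delta$ or to a vertex of a child.}

Say that the inside of $K$ is on its right. Let $e$ be an edge of $K$ at $x$. Let $F$ be the union of the faces that can be reached from the face on the right of $e$ by crossing edges outside $\LL$ from their right to their left. If one of these faces is incident with $\partial\Delta$ or with a child, the claim holds.

Otherwise, every edge with $F$ on exactly one side either lies on $K$ and has $F$ on its right, or lies outside $\LL$ and has $F$ on its left. Replace in $K$ the edges of the first kind by those of the second. This gives a flow between the ends of $K$. It contains a path that lies inside $K$ and avoids $e$ and all other arches. This path has fewer faces inside than $K$, contrary to the choice of $\LL$.

\stage{Claim 2. From every vertex $x$ of an arch $K$ there is a curve of length at most $2M+1$ to $\partial\Delta$ or to a vertex of an arch of weight at most $w(K)/2$.}

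Apply Claim~1 repeatedly. Unless we finish earlier, $M-1$ steps give a curve $\pi$ from $x$ through arches $K=K_1,\dots,K_M$, each a child of the previous one, with $w(K_M)>w(K)/2$. The other children of $K_1,\dots,K_{M-1}$ then have weight less than $w(K)/2$. Call them \emph{side arches}.

Take the part of $\Delta$ between $K_1$ and $K_M$, enlarge it slightly beyond these two arches, and remove thin neighbourhoods of the insides of the side arches. The result is a rectangle with strands $K_1,\dots,K_M$. It has a rewiring by Theorem~\ref{thm:rewire}. This rewiring is not realisable, as it would give a solution with fewer arches.

By Lemma~\ref{lem:route}, a curve of length at most $M$ joins the left side to the right side. It meets $\pi$, once $\pi$ is prolonged slightly to the top and the bottom. So we can go from $x$ to the left side in at most $2M$ steps. There we are on $\partial\Delta$, or one step away from a vertex of a side arch. This proves the claim.

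\smallskip
An arch that contains a vertex of $D$ has weight between $1$ and $n$. So at most $\log_2n+1$ applications of Claim~2 take us to $\partial\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nest}(1)]
Let the nest have order $r>2\rho$, and let $\Delta$ be slightly larger than its outermost disc. Follow a curve from the innermost disc to $\partial\Delta$, and mark its first meeting with each cycle. Consecutive cycles have opposite orientations, so no step has two marks in its interior. The curve thus has length at least $r/2>\rho$, and Theorem~\ref{thm:shallow} applies.
\end{proof}

\subsection{The logarithm is necessary}

This subsection is not used in the algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:nest}(2)]
We draw in the half-plane $y\ge0$, with the vortex along the line $y=0$. For $1\le i\le r$, \emph{lane $i$} is the line $y=i$, directed to the right for even $i$ and to the left for odd $i$.

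A \emph{gate of level $i$} consists of two nested, oppositely directed $\sqcap$-shaped curves with their feet on $y=0$. In an \emph{early} gate, the top of the outer curve is a segment of lane $i$, and the inner curve has height $i-\frac13$. In a \emph{late} gate, the top of the inner curve is a segment of lane $i$, and the outer curve has height $i+\frac13$. In both cases the curve that shares a segment with the lane has the direction of the lane. The vertices are the feet and the points where a vertical leg meets a lane. The edges that contain the tops of the two curves are the \emph{top edges} of the gate.

A \emph{cable} passes through a sequence of gates, each either from left to right or from right to left. Consecutive gates are joined by two vortex edges, so that the curves directed along the cable form one path, and the other curves form a path in the opposite direction. A \emph{pyramid of level $i$} is a cable through early gates of levels $1,\dots,i$ and then late gates of levels $i,\dots,1$, placed side by side in the direction of travel.

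For $p\in\{1,2,3\}$ we define a block $W(i,p)$. It occupies an interval of the line $y=0$ and carries $p$ numbered cables across it, in any prescribed directions.
\begin{itemize}
\item $W(0,p)$ has no gates.
\item For $i\ge1$ and $p\ge2$, cable $p$ is a pyramid of level $i$. Under each of its gates, of level $j$ say, stands a block $W(j-1,p-1)$. The other cables pass through these blocks in turn.
\item For $i\ge1$, $W(i,1)$ is a block $W(i,3)$ whose cables alternate in direction and are joined into one, in the order $1,2,3$.
\end{itemize}
Take $W(r,1)$, and close the lanes above it so that they form a nest of order $r$ with lane $r$ innermost. The terminals are the ends of the two paths of the cable, so there is a solution. Every vertical line crosses at most six vortex edges, so the vortex has bounded width. The largest size $n_i$ of a block of level $i$ satisfies $n_i\le2\sum_{j<i}n_j+O(i^2)$, which gives $n_r=2^{O(r)}$.

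The \emph{guards} of a pyramid are the first and last vertices that the lanes have in common with it. On lane $j$ they are ends of the outer top edges of the two gates of level $j$: the near end for the early gate and the far end for the late gate. The cables of each block are traversed in the order of their numbers. Hence the pyramid directly under a gate is traversed before the pyramid that contains this gate.

Given any solution, trace both paths from the beginning of the cable, one forwards and the other backwards. We show by induction that they pass through the top edges of all gates, in the order of the cable. Suppose that they have just passed a gate $g'$, or are at the beginning, and let $g$ be the next gate. They are in the subgraph formed by the far legs of $g'$, the near legs of $g$ and the edges between these legs. Apart from the top edges of $g'$ and $g$, only two kinds of edges join this subgraph to the rest.

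The first kind are lane edges that lead under $g'$ or $g$. They end in guards of earlier pyramids, which have already been used.

The second kind are lane edges that lead out of the current pyramid at a guard. If this is the guard of the early gate $g$, then the lane edge and the leg both enter the guard or both leave it, so no path can pass from one to the other. If it is the guard of the late gate $g'$, then it lies on the path that used the outer top edge of $g'$. This top edge and the lane edge both enter the guard or both leave it, so again the lane edge cannot be used.

Hence the two paths leave through the two top edges of $g$. It follows that every solution contains all guards, including those on lane $r$.
\end{proof}

\section{Taming Spirals}\label{sec:spiral}

A single step can cross a solution many times, for example when a path winds around a handle. The objective of this section is to avoid such steps. An \emph{anchor} of a point $x\in\Sigma$ is a curve that starts at $x$ and either ends on $\partial\Sigma$ or has a non-contractible closed subcurve.

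\begin{theorem}\label{thm:light}
There is a constant $c$ with the following property. Let $Z\subseteq\Sigma$ be a finite set of points, each of which has an anchor of length at most $r$. If there is a solution, then there is a solution $\LL$ such that every point of $Z$ has an anchor that consists of at most $r+c$ steps, each meeting $\LL$ at most $c$ times.
\end{theorem}

\begin{proof}
Follow each given anchor, erasing contractible loops as they arise, until it reaches $\partial\Sigma$ or closes a non-contractible loop. Contractible loops are two-sided, so this does not increase the length. The anchors are now simple, except possibly at their last points. Let $\SSS$ be the finite set of their steps. Let $\crs(\gamma,\LL)$ be the number of crossings of $\LL$ with the interior of $\gamma$, and choose a solution $\LL$ that minimises
\[
\Phi(\LL)=\sum_{\gamma\in\SSS}\max\{0,\ \crs(\gamma,\LL)-M\}.
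\]
Let $c_0\ge M$ be a large constant. An anchor whose steps all have at most $c_0$ crossings needs no change. So consider another anchor, and let $\gamma$ be its first step with $\crs(\gamma,\LL)>c_0$.

\stage{Step 1. Finding a rectangle.}
Let $\tau$ be a part of $\gamma$ that contains exactly the first $c_0$ crossings, and let $N$ be a thin disc around $\tau$. All edges pass through $N$ from the same side, the \emph{back}, to the other side, the \emph{front}. From each of its $c_0$ points on the front, follow $\LL$ until it returns to $N$ or reaches a cuff. We obtain $c_0$ disjoint arcs of $\Sigma\setminus\Int N$.

None of these arcs cuts off a disc. Such a disc would contain no cuff, so inside it $\LL$ would pair off its points on the front with its points on the back. The arc would then return to the crossing at which it started, giving a cycle in $\LL$.

By Lemma~\ref{lem:stacks}, the arcs form a bounded number of stacks. At most two bands contain an end of $N$. So if $c_0$ is large, there is a stack of $M$ arcs that start at consecutive points of the front, and that end either all on the back or all on a cuff.

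Suppose that they end on a cuff, and let $I$ be the segment spanned by their ends. Every other chord with an end on $I$ stays in a band, and so has both ends on $I$. Follow $\LL$ onwards from the end of each arc. By (V), before it visits a cuff vertex outside $I$, it reaches its terminal or the bag of an end of $I$. This gives $M$ disjoint paths, so $M\le2h+k$, a contradiction.

Hence the arcs end on the back. Their bands contain no other part of $\LL$, since such a part would have to come from the front or from a cuff. Slightly enlarged, the bands form a rectangle $R$ whose left side is on the front and whose right side is on the back. Its strands $Q_1,\dots,Q_M$, numbered from bottom to top, all run from left to right. By Theorem~\ref{thm:rewire}, $R$ has a rewiring $\mu$. It has $M-\delta$ pairs for some $\delta\ge1$.

Obtain $G$ from $D\cap R$ by deleting every edge outside $\LL$ that is crossed by a step in $R$ starting on the left or the right side.

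\stage{Step 2. The rewiring is not realisable in $G$.}
Suppose that it is realised by $P_1,\dots,P_{M-\delta}$, numbered from bottom to top. The ends of $P_j$ are ports of strands with indices between $j$ and $j+\delta$. The upper and the lower envelope of two left-to-right paths in $R$ are again such paths. Replace $P_j$ by its upper envelope with $Q_j$, and then by the lower envelope of the result with $Q_{j+\delta}$. The paths keep their ends and remain disjoint, and now $P_j$ lies between $Q_j$ and $Q_{j+\delta}$.

For a point $x\in R$ on none of these paths, let $\eta(x)$ count the strands below $x$, and let $\eta'(x)$ count the paths $P_j$ below $x$. Then $0\le\eta-\eta'\le\delta$. This difference is $0$ on the bottom and $\delta$ on the top.

Let $\sigma$ be a maximal subcurve in $R$ of a step in $\SSS$, shortened slightly if it ends on $D$. Direct it, from $x$ to $y$ say, so that it crosses left-to-right paths upwards. It crosses the strands $\eta(y)-\eta(x)$ times and the new paths $\eta'(y)-\eta'(x)$ times. The second number is at most the first in each of the following cases.
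\begin{itemize}
\item If $x$ is on the bottom or $y$ is on the top, this follows from the bounds on $\eta-\eta'$.
\item If $x$ is on the top or $y$ is on the bottom, both numbers are zero.
\item If $\sigma$ has an end on the left or the right side, it crosses no edge of $G$ outside $\LL$.
\end{itemize}
In the remaining case the whole step lies in $R$, and it crosses the new paths fewer than $M$ times.

Thus replacing the strands by the paths $P_j$ increases no term of $\Phi$. The result contains a solution $\LL'$. Some port is unused, so $\LL'$ does not contain the passage through $N$ at that port. Hence $\crs(\gamma,\LL')<\crs(\gamma,\LL)$ and $\Phi(\LL')<\Phi(\LL)$, a contradiction.

\stage{Step 3. A new anchor.}
By Lemma~\ref{lem:route}, some curve in $R$ joins the left side to the right side and has length at most $M$ with respect to $G$. Take a minimal subcurve of it with the following two properties. It starts on the left side or on an edge deleted on account of the left side. It ends on the right side or on an edge deleted on account of the right side. No deleted edge crosses the interior of this subcurve. Adding one step at each end gives a curve $\beta$ in $R$ from the left side to the right side, of length at most $M+2$ with respect to $D$. Each of its steps crosses each strand at most once.

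Close $\beta$ along $\tau$. The resulting curve is homotopic to a strand closed through $N$. It is non-contractible, since no strand cuts off a disc from $\Sigma\setminus\Int N$. Now follow the old anchor up to $\gamma$, continue along $\gamma$ to this closed curve, and traverse it. This gives an anchor with at most $r+M+3$ steps, each meeting $\LL$ at most $c_0+2$ times. So $c=c_0+3$ has the required property.
\end{proof}

We call a step \emph{light} if it meets $\LL$ at most $c$ times.

\section{From Anchors to Tree Decompositions}\label{sec:alg}

We can now solve the problem on a surface with vortices.

\begin{theorem}\label{thm:near}
For fixed $h$ and $k$, one can decide in time $n^{O(\log n)}$ whether an $h$-nearly embedded instance has a solution.
\end{theorem}

After subdividing edges, we may assume that $D_0$ is a subgraph of a triangulation $\TT$ of $\Sigma$ of polynomial size. Let $B$ be the graph of the barycentric subdivision of $\TT$. Its vertices, which we call \emph{nodes}, are the vertices, edges and triangles of $\TT$, each identified with its centre.

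In the next two subsections $\Sigma$ is oriented. There the vortices play no role, and $\LL$ may be any set of disjoint paths in $D_0$ with their ends on $\partial\Sigma$.

\subsection{A list of paths}

A \emph{dual walk} is a walk in $B$ that passes from triangle to triangle across edges of $\TT$. It is \emph{forward} if it crosses edges of $D_0$ only from their right to their left, and \emph{backward} if its reverse is forward. Its \emph{load} is the number of its crossings with $\LL$.

Give the $i$-th edge of $\TT$ the weight $2^i$. Compare dual walks first by load and then by the total weight of the edges they cross. A cheapest forward walk from a set of triangles to a given triangle is then a path, and it is unique. The next lemma uses Schrijver's idea \cite{Sch} of enumerating homology classes.

\begin{lemma}\label{lem:list}
Without knowing $\LL$, one can compute in polynomial time a set $\PP$ of paths of $B$ that contains all single nodes, and all subpaths of the cheapest forward walk between any two triangles.
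\end{lemma}

\begin{proof}
Choose a bounded number of oriented paths and cycles of $\TT$ that form a basis of $H_1(\Sigma,\partial\Sigma;\mathbb Q)$. The \emph{signature} of a dual walk is the vector of its signed crossing numbers with them. The load of a forward walk is its signed crossing number with the relative cycle $\LL$. So two forward walks with the same ends and the same signature have the same load.

The signatures of dual paths lie in a box of polynomial size. Run a shortest path algorithm on the pairs (triangle, signature in this box). For all ends and all signatures, it finds a forward walk of least weight among those that stay in the box. By uniqueness, the cheapest forward walks are among the walks found. Let $\PP$ consist of the single nodes and of all subwalks of these walks that are paths.
\end{proof}

\subsection{The decomposition}

The bags will be unions of root paths of a spanning forest, as in the known bounds on the tree-width of embedded graphs of small radius \cite{Epp,Grohe}.

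\begin{lemma}\label{lem:decomp}
Suppose that every node has an anchor that consists of at most $r$ light steps, where $r\ge1$. Then $B$ has a tree decomposition in which every bag is the union of $O(r)$ paths of $\PP$ and contains $O(r)$ nodes on $\LL$.
\end{lemma}

\begin{proof}
Measure distances by the number of light steps. Let $C$ be a large constant. The \emph{roots} are the nodes on $\partial\Sigma$, together with a maximal set $Z$ of nodes at distance more than $Cr$ from each other and from $\partial\Sigma$. Every node is at distance $O(r)$ from a root.

We grow a forest from the roots in rounds of four phases. In each of the first two phases we attach all nodes that have a neighbour in the forest. In the third phase we consider every triangle that can be reached from a triangle of the forest by a forward walk of load at most $c$, and we take the cheapest such walk. These walks belong to $\PP$, and by uniqueness their union is a forest. We attach each new node on them to its predecessor. The fourth phase does the same with backward walks.

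A light step follows a forward or a backward dual walk of load at most $c$. Hence, after $j+1$ rounds, the forest contains all nodes of all triangles traversed by a curve of $j$ light steps from a root. In particular, it spans $B$ after $O(r)$ rounds. Conversely, the root path of a node added within $j$ rounds is the union of $O(j)$ paths of $\PP$. It contains $O(j)$ nodes on $\LL$, and its ends are at distance $O(j)$.

Let $z\in Z$. Its anchor cannot reach $\partial\Sigma$, so it has a non-contractible closed subcurve. The nodes of the triangles that it traverses are added within $r+1$ rounds. They are at distance $O(r)$ from their roots and from $z$, with a constant independent of $C$. For large $C$ they all belong to the tree of $z$. So some edge of $B$ closes a non-contractible cycle with this tree.

Define a multigraph $G^*$ whose vertices are the roots and the faces of $B$. Join each face to the roots of its three corners, and to the faces with which it shares an edge outside the forest. Shrinking every tree to its root shows that $G^*$ can be drawn in $\Sigma$. In this drawing, every root lies on $\partial\Sigma$ or on a non-contractible cycle of length two, and every other vertex is adjacent to a root.

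It follows that $G^*$ has bounded tree-width. Otherwise it would contain a large wall \cite{GM5}, and hence a large wall drawn in an open disc of $\Sigma$; see \cite[Section~4]{DKMW}. All paths of length at most two from a central vertex of that wall would stay in the disc, which is impossible.

Take a tree decomposition of $G^*$ of bounded width. In each bag, discard the roots and replace every face by the root paths of its three corners. A node $x$ arises from exactly those faces that have a corner in the subtree below $x$. Walking around this subtree shows that these faces form a connected subgraph of $G^*$. So the bags that contain $x$ form a subtree. Every edge of $B$ lies on a face. We have therefore obtained the required tree decomposition.
\end{proof}

\subsection{Dynamic programming}

The decomposition depends on $\LL$, so the algorithm has to search for it. The next lemma combines the limited linkages of \cite{JRST} with the dynamic programming over candidate bags of \cite{BT}.

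\begin{lemma}\label{lem:dp}
Let an instance, a list $\XX$ of vertex sets that each contain all terminals, and an integer $w\ge k$ be given. There is an algorithm with running time $|\XX|^{O(1)}n^{O(w)}$ that accepts only solvable instances, and that accepts whenever there are a solution $\LL$ and a tree decomposition of $D$ whose bags belong to $\XX$ and contain at most $w$ vertices of $\LL$ each.
\end{lemma}

\begin{proof}
A \emph{part} is $V(D)$ or the vertex set of a weak component of $D-X$ for some $X\in\XX$. We process the parts $C$ by increasing size, and we mark patterns with at most $w$ pairs in $C$. The empty pattern is always marked.

Try every $X\in\XX$ that meets $C$ and for which all components of $D[C\setminus X]$ are parts. Try every set $Y$ of at most $w$ vertices of $X\cap C$, and every set of at most $2w$ edges of $D[C]$ incident with $Y$. Try all marked patterns for the components of $D[C\setminus X]$ that have at most $2w$ pairs in total and that contain the other ends of the chosen edges. Regard each of their pairs as a path of length at most one. If these paths, $Y$ and the chosen edges form a linkage with at most $w$ paths, mark its pattern. Every marked pattern is the pattern of a linkage in $D[C]$. We accept if the pattern of the instance is marked for $V(D)$.

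Now let $\LL$ and a tree decomposition be as in the statement. Let $C$ be $V(D)$ or a component of $D-X_0$ for a bag $X_0$. In the second case every path of $\LL[C]$ is entered from a vertex of $X_0$. So in both cases $\LL[C]$ has at most $w$ paths. We show by induction on $|C|$ that its pattern is marked.

Let $X$ be the bag nearest to $X_0$ that meets $C$, or any non-empty bag if $C=V(D)$. It contains all neighbours of $C$ outside $C$. Hence the components of $D[C\setminus X]$ are components of $D-X$. The induction hypothesis applies to them, and the choices given by $\LL$ mark the pattern of $\LL[C]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
We no longer assume that $\Sigma$ is orientable.

\stage{Step 1. Deleting irrelevant vertices.}
For a vertex $v$ of $D_0$, let $K(v)$ be the union of the closed triangles of $\TT$ that are met by a curve of length at most $\rho$ from $v$. It can be computed by breadth-first search, keeping track of the side from which edges cross. Suppose that $K(v)$ avoids $\partial\Sigma$ and contains no non-contractible closed curve. This can be tested in polynomial time. Each boundary curve of a thin neighbourhood of $K(v)$ then bounds a disc. As $\partial\Sigma\ne\emptyset$, one of these discs contains $K(v)$. By Theorem~\ref{thm:shallow}, $v$ is irrelevant. We delete it from $D$, keep $\TT$, and repeat.

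When this process stops, every vertex $v$ of $D_0$ has an anchor of length $O(\rho)$. This is clear if $K(v)$ meets $\partial\Sigma$. Otherwise $K(v)$ contains a non-contractible cycle of $\TT$. Join $v$ to each vertex of this cycle by a curve of length at most $\rho+1$. For some edge of the cycle, the curves to its two ends and a step along it form a non-contractible loop.

Every node is one step away from a vertex of $D_0$ or from $\partial\Sigma$. Suppose that the instance is solvable. By Theorem~\ref{thm:light}, there is a solution $\LL$ for which every node has an anchor of at most $r=O(\log n)$ light steps.

\stage{Step 2. Non-orientable surfaces.}
If $\Sigma$ is orientable, Lemma~\ref{lem:decomp} gives a tree decomposition of $B$. Its bags come from a list of $n^{O(r)}$ sets that can be computed without knowing $\LL$.

Otherwise, lift $B$, $D_0$ and the chords of $\LL$ to the orientable double cover. Let $\tilde B$ be the lift of $B$. The fundamental group of $\Sigma$ is free, so a non-contractible loop traversed twice lifts to a non-contractible loop. Hence every node of $\tilde B$ has an anchor of at most $2r$ light steps, and Lemma~\ref{lem:decomp} applies to $\tilde B$.

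The preimage of a one-sided cycle of $B$ is connected, and at most $h$ one-sided cycles are pairwise disjoint. By the Helly property of subtrees, there are at most $h$ bags whose union meets all these preimages. Let $U$ be the projection of this union. Then $B-U$ has no one-sided cycle, so it has a lift $\varphi_U\colon B-U\to\tilde B$. We fix one such lift for each $U$. As $X$ ranges over the bags, the sets $U\cup\varphi_U^{-1}(X)$ form a tree decomposition of $B$. Its bags again come from a computable list of $n^{O(r)}$ sets.

In both cases each bag contains $O(r)$ nodes on $\LL$. It also contains only $O(r)$ nodes on $\partial\Sigma$, because dual walks avoid $\partial\Sigma$.

\stage{Step 3. Adding the vortices.}
Subdivide every edge of $D_0$ once, so that $D_0$ becomes a subgraph of $B$. To each node on a cuff, assign the bag of the last vertex $u_j$ at or before it on that cuff. Add to each set the vortex bags assigned to its nodes, and all terminals. Then discard the nodes that are not vertices of $D$.

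The nodes to which a given vortex vertex is assigned form a path of $B$. So we obtain a tree decomposition of $D$. Its bags contain $O(r)$ vertices of $\LL$ and belong to a computable list of $n^{O(r)}$ sets. The theorem follows from Lemma~\ref{lem:dp}.
\end{proof}

\section{From Near-Embeddings to Excluded Minors}\label{sec:minor}

It remains to deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:near}. We use the structure theorem of Robertson and Seymour \cite{GM16} in the form of \cite[Theorem~4]{DKMW}. For its algorithmic version see \cite{DHK,GKR}. The \emph{torso} of a bag is the graph it induces, with its intersection with each neighbouring bag made into a clique.

\begin{theorem}\label{thm:structure}
For every graph $H$ there are an integer $h$ and a polynomial-time algorithm that computes, for every $H$-minor-free graph, a rooted tree decomposition $(V_t)$ in which neighbouring bags share at most $h$ vertices, together with the following data for each $t$.
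\begin{enumerate}
\item A set $A_t\subseteq V_t$ of at most $h$ vertices, and a representation $G_0\cup\dots\cup G_q$ of the torso of $V_t$ minus $A_t$, with $0\le q\le h$, that satisfies (1) and (2) of Definition~\ref{def:near}.
\item For every child $t'$ of $t$, a set containing $(V_t\cap V_{t'})\setminus A_t$ that is a bag of a vortex or a clique of $G_0$ with at most three vertices.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to decide whether there is a solution, since one can then be found by deleting edges one at a time. Apply Theorem~\ref{thm:structure} to the underlying graph of $D$. Let $D^t$ be the subgraph induced by the bags of $t$ and its descendants. Let $S_t$ consist of the terminals in $D^t$ and the vertices that $V_t$ shares with its parent.

The \emph{type} of $(D^t,S_t)$ records which sets of ordered pairs of distinct vertices of $S_t$ can be joined by internally disjoint paths with no inner vertex in $S_t$. There are boundedly many types, and the type at the root gives the answer. We compute the types from the leaves upwards.

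Consider $t$. For each child $t'$, replace $D^{t'}$ by a smallest digraph of the same type on $S_{t'}$, which we call a \emph{gadget}. Gadgets have bounded size and can be found by exhaustive search. The replacement does not change the type at $t$. The vertices of a gadget outside $V_t$ are \emph{private}.

To test a set of pairs, put $A=A_t\cup S_t$. The required paths use a bounded number of edges incident with $A$, and we try all choices for these edges. A bounded number of gadgets have a private vertex that lies in $A$ or is incident with a chosen edge. We also try all choices for the edges used in these gadgets. Now delete all edges incident with $A$ and all edges of these gadgets. What remains to be found is a linkage with a bounded number of paths, whose ends lie in $V_t\setminus A$, and we try all its possible patterns. This gives polynomially many instances. We turn each of them into a nearly embedded instance.

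A remaining gadget that is attached within a vortex bag is added to that vortex. For this we use a new copy of the bag and a new isolated vertex on the cuff.

Any other gadget is attached within a clique of $G_0$ with at most three vertices. Replace it by the edges $(a,b)$ between its attachments for which it contains an $a$--$b$ path whose inner vertices are private. These edges can be drawn along edges of $G_0$. Any two of them share a vertex, so at most one path of a linkage uses them. Substituting paths of the gadgets for the new edges therefore gives disjoint walks. Hence the answer is unchanged.

Finally we establish (3) of Definition~\ref{def:near}. Open a new cuff at every terminal that is not in a vortex. Then, for every vertex $u$ on a cuff, subdivide its edges in the surface close to $u$. Move the cuff so that it passes through the new vertices and $u$ lies only in the vortex. Each new vertex gets a bag that consists of itself and the old bag of $u$.

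All parameters are bounded in terms of $H$ and $k$, so Theorem~\ref{thm:near} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Order the strong components topologically. A path leaves each initial segment of this order at most once, so a solution leaves it along at most $k$ edges. Use these sets of edges, each edge labelled by its path, as the states of a dynamic programme. There are $n^{O(k)}$ states. A transition asks for a linkage with at most $k$ paths in one strong component, and Theorem~\ref{thm:main} applies.

To find a subdivision of $F$, try all choices for the branch vertices and for the first and last edge of each subdividing path. What remains is a disjoint paths problem with a bounded number of pairs. Finally, the tree-like models of \cite{AKKW} show that $F$ is a butterfly minor of a digraph if and only if that digraph contains a subdivision of one of finitely many digraphs determined by $F$.
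\end{proof}

\section{Conclusion}

We have shown that the directed disjoint paths problem with a fixed number of terminals can be solved in quasi-polynomial time on every proper minor-closed class. The irrelevant vertex technique survives in the presence of vortices, but the number of cycles it needs grows from a constant to $\Theta(\log n)$.

The main open question is whether Theorem~\ref{thm:main} holds with a polynomial running time. The logarithm enters our proof only through the halving argument in Theorem~\ref{thm:shallow}, and Theorem~\ref{thm:nest}(2) shows that it cannot be removed there. A polynomial algorithm would therefore need a further idea.

It would also be good to have an explicit bound for the constant $M$ of Theorem~\ref{thm:rewire}, which we obtained from Higman's lemma and compactness. Finally, our theorem excludes an undirected minor. For the structure theory that begins with \cite{KK}, the corresponding question is which classes closed under butterfly minors admit an efficient algorithm for disjoint paths.

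\end{document}
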